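\documentclass[12pt,a4paper]{amsart}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{pro}{Problem 1}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\NN}{\mathbb N}
\newcommand{\HH}{\mathcal H}
\newcommand{\MM}{\mathcal M}
\newcommand{\PP}{\mathcal P}
\newcommand{\TT}{\mathcal T}
\newcommand{\BB}{\mathcal B}
\newcommand{\ba}{\mathbf a}
\newcommand{\bff}{\mathbf f}
\newcommand{\bz}{\mathbf z}
\newcommand{\la}{\lambda}
\newcommand{\ep}{\varepsilon}
\DeclareMathOperator{\vol}{vol}

\begin{document}

\title[A sharp Jarn\'ik type theorem]{A sharp inhomogeneous Jarn\'ik type theorem for manifolds without monotonicity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Badziahin, Harrap and Hussain proved a Jarn\'ik type convergence theorem for dual approximation on planar curves, with a monotonic approximating function and a $C^{(2)}$ inhomogeneous function. We extend it to non-degenerate $m$-dimensional manifolds in $\RR^n$, remove the monotonicity, and find exactly how smooth the inhomogeneous function has to be. For Hausdorff $s$-measure with $m-1<s<m$, the theorem holds for all such manifolds and all inhomogeneous functions of class $C^{(\alpha)}$ if and only if $\alpha>(n-m+1)(m+1-s)/2$. This settles a problem posed by those authors, whose answer depends on the codimension and on $s$.
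\end{abstract}

\maketitle

\section{Introduction}

A theorem of Jarn\'ik type determines the Hausdorff measure of a set of well approximable points from the behaviour of a series. For dual approximation on manifolds the divergence half has been known in great generality for some time. This paper is about the convergence half, and about which of its customary hypotheses are really needed.

\subsection{Inhomogeneous dual approximation}
Given $\psi:\NN\to[0,\infty)$ and an \emph{inhomogeneous function} $\la:\RR^n\to\RR$, let $W(\la,\psi)$ be the set of $\mathbf y\in\RR^n$ for which
\[
|a_0+\ba\cdot\mathbf y+\la(\mathbf y)|<\psi(|\ba|)
\]
has infinitely many solutions $(a_0,\ba)\in\ZZ\times(\ZZ^n\setminus\{\mathbf 0\})$. Here $|\ba|=\max_i|a_i|$. When $\psi(q)=q^{-\tau}$ we write $W(\la,\tau)$. We do not assume that $\psi$ is monotonic unless we say so.

\subsection{Diophantine approximation on manifolds}
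Let $1\le m<n$. Our questions are local, so we take each $m$-dimensional manifold in the form $\MM=\bff(U)$, where $U\subset\RR^m$ is open and
\[
\bff(x)=(x_1,\dots,x_m,f_{m+1}(x),\dots,f_n(x))
\]
is continuously differentiable. As in \cite{KM}, $\bff$ is \emph{$l$-non-degenerate at $x$} if it is $C^{(l)}$ near $x$ and its partial derivatives at $x$ of orders $1,\dots,l$ span $\RR^n$. Necessarily $l\ge2$. We call $\MM$ \emph{non-degenerate with respect to $\HH^s$} if this holds, for some $l=l(x)$, at $\HH^s$-almost every $x$.

For non-integral $\alpha>0$, the class $C^{(\alpha)}$ consists of the functions whose derivatives of order $\lfloor\alpha\rfloor$ are locally H\"older with exponent $\alpha-\lfloor\alpha\rfloor$. By $\la|_\MM\in C^{(\alpha)}$ we mean $\la\circ\bff\in C^{(\alpha)}(U)$. For $s\in(m-1,m]$, the series attached to $\HH^s(W(\la,\psi)\cap\MM)$ is
\begin{equation}\label{sum}
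\sum_{q=1}^\infty\psi(q)^{s-m+1}q^{n+m-s-1}.
\end{equation}

\subsubsection{The classical results}
Suppose first that $\la\equiv0$ and $\psi$ is monotonic. After the work of Kleinbock \& Margulis \cite{KM}, the convergence theorem for $s=m$ was proved by Beresnevich \cite{Ber02} and by Bernik, Kleinbock \& Margulis \cite{BKM}. The divergence theorem for $s<m$ is due to Beresnevich, Dickinson \& Velani \cite{BDV}. Its convergence counterpart is the remaining part of the Generalised Baker--Schmidt Problem.

The expected Hausdorff dimension was obtained by R.\,C.~Baker \cite{Bak} for planar curves, by Bernik \cite{Bern} for the Veronese curves, and by Beresnevich, Bernik \& Dodson \cite{BBD} for general curves when $\tau$ is close to $n$. The Hausdorff measure statement was proved by Hussain \cite{Hus} for the parabola and by Huang \cite{Hua} for planar curves.

\subsubsection{Functional inhomogeneous approximation}
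For monotonic $\psi$, Badziahin, Beresnevich \& Velani \cite{BBV} showed that $\HH^s(W(\la,\psi)\cap\MM)=\HH^s(\MM)$ whenever $\MM$ is non-degenerate, $\la|_\MM\in C^{(2)}$ and \eqref{sum} diverges. They also proved the convergence statement for $s=m$ on $l$-non-degenerate manifolds, assuming $\la|_\MM\in C^{(l)}$. Our starting point is the next result.

\begin{thm}[Badziahin--Harrap--Hussain \cite{BHH}]\label{bhh}
Let $s\in(0,1)$, let $\mathcal C$ be a $C^{(2)}$ planar curve whose curvature vanishes only on an $\HH^s$-null set, let $\la|_{\mathcal C}\in C^{(2)}$ and let $\psi$ be decreasing. If $\sum_q\psi(q)^sq^{2-s}<\infty$, then $\HH^s(W(\la,\psi)\cap\mathcal C)=0$.
\end{thm}

The same paper asks for the following extension.

\begin{pro}
Let $\MM$ be non-degenerate, $\la|_\MM\in C^{(2)}$ and $\psi$ decreasing. Does the convergence of \eqref{sum} imply that $\HH^s(W(\la,\psi)\cap\MM)=0$?
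\end{pro}

As in Theorem~\ref{bhh}, we understand non-degeneracy here with respect to $\HH^s$.

\subsubsection{Further remarks}
Hussain, Schleischitz \& Simmons \cite{HSS} gave a positive answer, without monotonicity, for hypersurfaces of dimension at least two whose Hessian is non-singular outside an $\HH^s$-null set. Certain manifolds of higher codimension are treated in \cite{HS}. In the homogeneous setting, monotonicity was removed for curves when $s=1$ by Beresnevich \cite{Ber05} and Budarina \& Dickinson \cite{BD}, and for the parabola when $s\le1$ by Huang \cite{Hua2}. Its removal in general is raised as a problem in \cite{BBV}. One cannot go so far as to replace $\psi(|\ba|)$ by an arbitrary function of $\ba$, even on the parabola \cite{HSS2}.

\subsection{Statements}
Put
\[
\alpha(s):=\frac{(n-m+1)(m+1-s)}{2}.
\]

\begin{thm}\label{main}
Let $s\in(m-1,m]$ and let $\MM\subset\RR^n$ be an $m$-dimensional manifold, non-degenerate with respect to $\HH^s$. Suppose that $\la|_\MM\in C^{(\alpha)}$ for some $\alpha>\alpha(s)$. Then for every function $\psi:\NN\to[0,\infty)$,
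\[
\HH^s(W(\la,\psi)\cap\MM)=0\qquad\text{if}\qquad\sum_{q=1}^\infty\psi(q)^{s-m+1}q^{n+m-s-1}<\infty.
\]
\end{thm}

For planar curves this removes monotonicity from Theorem~\ref{bhh} and lowers the smoothness of $\la$ to any $\alpha>2-s$. At $\alpha=\alpha(s)$ the conclusion fails, however quickly $\psi$ decays. To state this, let
\[
\MM_{m,n}:=\{(x_1,\dots,x_m,x_1^2,\dots,x_1^{n-m+1}):x\in\RR^m\}.
\]
This manifold is non-degenerate everywhere, and is the Veronese curve when $m=1$.

\begin{thm}\label{sharp}
Let $s\in(m-1,m)$. For every $\psi:\NN\to(0,\infty)$ there is a function $\la\in C^{(\alpha(s))}(\RR^n)$ such that $\HH^s(W(\la,\psi)\cap\MM_{m,n})=\infty$.
\end{thm}

Comparing $\alpha(s)$ with $2$ gives the answer to Problem~1.

\begin{cor}
Let $s\in(m-1,m)$. Problem~1 has a positive answer for all $m$-dimensional manifolds in $\RR^n$ if and only if either $n-m=1$, or $n-m=2$ and $s>m-\frac13$.
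\end{cor}

The two theorems and the divergence result of \cite{BDV} also give the largest possible dimension.

\begin{cor}
Let $\tau>n$ and $\alpha>(n-m+1)/2$. If $\MM$ is non-degenerate everywhere and $\la|_\MM\in C^{(\alpha)}$, then
\[
\dim\big(W(\la,\tau)\cap\MM\big)\le\max\Big\{m-1+\frac{n+1}{\tau+1},\ m+1-\frac{2\alpha}{n-m+1}\Big\}.
\]
On $\MM_{m,n}$ equality holds for some $\la\in C^{(\alpha)}$.
\end{cor}

A particular manifold may need less smoothness than the extreme example $\MM_{m,n}$. We deduce Theorem~\ref{main} from the following more precise statement.

\begin{thm}\label{local}
Let $s\in(m-1,m]$ and let $\bff$ be $l$-non-degenerate at every point of $U$. Put
\[
\sigma:=s-m+1,\qquad L:=n-m+1,\qquad\omega:=\min\Big\{\frac L2,\frac{lm}{m+1}\Big\}.
\]
If $\la|_\MM\in C^{(\alpha)}$ with $\alpha>l-\sigma(l-\omega)$, then $\HH^s(W(\la,\psi)\cap\MM)=0$ for every $\psi:\NN\to[0,\infty)$ such that \eqref{sum} converges.
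\end{thm}

\begin{rem}
Since $1\le\omega<l$, the condition $\la|_\MM\in C^{(l)}$ is always sufficient. If in addition $\psi$ is monotonic and $\la|_\MM\in C^{(2)}$, our convergence theorems combine with \cite{BBV} to give a zero--full law. We do not address divergence for non-monotonic $\psi$.
\end{rem}

Several ingredients of the proof are borrowed. The division according to the size of the gradient comes from \cite{Ber02,BKM,BBV}. In \S\ref{IIa} we use a height function of the kind introduced by Eskin, Margulis \& Mozes \cite{EMM} and applied to dimension estimates in \cite{KKLM}. There we also subtract two inhomogeneous solutions, as in the transference principle of \cite{BV10}. In \S\ref{IIb} we use, at every scale, the alternative that the integer points attached to a small cube are either few or lie in a proper subspace. Single-scale arguments of this sort appear in \cite{BBD,BHH}. The Cantor set in \S\ref{counter} is built with sub-levels, as in the Mass Transference Principle \cite{BV06}.

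\section{Preliminaries}

We keep the notation $\sigma,L,\omega$ and use the Vinogradov symbols in the usual way. The Lebesgue measure of $E$ is $|E|$.

\subsection{Hausdorff measure and content}
The content $\HH^s_\infty(E)$ is the infimum of $\sum_i(\operatorname{diam}B_i)^s$ over all countable covers $\{B_i\}$ of $E$. It is countably subadditive and has the same null sets as $\HH^s$. This gives the Hausdorff--Cantelli lemma:
\begin{equation}\label{HC}
\sum_i\HH^s_\infty(E_i)<\infty\quad\Longrightarrow\quad\HH^s(\limsup E_i)=0.
\end{equation}

Let $\rho$ be the reciprocal of a large integer. \emph{Implied constants, and constants denoted by $C$, never depend on $\rho$} unless we indicate otherwise. A half-open cube $I\subset\RR^m$ of side $r(I)$ splits into $\rho^{-m}$ \emph{children} of side $\rho\,r(I)$. Starting from a cube $I_0$ of side $r_0$ we obtain a tree whose cubes of level $t$ have side $r_t=r_0\rho^t$.

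A \emph{weighting} of $I$ assigns numbers $b(J)\in[1,1/\rho]$ to its children so that
\begin{equation}\label{weight}
\#\{J:b(J)\le b\}\ll b\rho^{1-m}\qquad\text{for all }b\ge1.
\end{equation}
The constant $1/\rho$ is a weighting, and so is the minimum of boundedly many weightings. If every cube of the tree is weighted, put $w(I_0)=1$ and $w(J)=b(J)w(I)$ for each child $J$ of $I$.

\begin{lem}\label{tree}
At most $X(C\rho^{1-m}\log(1/\rho))^t$ cubes of level $t$ satisfy $w(I)\le X$.
\end{lem}

\begin{proof}
A dyadic summation of \eqref{weight} gives $\sum_Jb(J)^{-1}\le C\rho^{1-m}\log(1/\rho)$. So the sum of $w(I)^{-1}$ over level $t$ is at most the $t$-th power of this quantity.
\end{proof}

\subsection{Auxiliary lemmas}
For a cube $I$ let $\|h\|_I=(|I|^{-1}\int_Ih^2)^{1/2}$, and let $d_I(h_1,\dots,h_j)$ be the volume, in this Euclidean norm, of the parallelepiped spanned by $h_1,\dots,h_j$. We omit the subscript for the unit cube. Let $\PP_e$ be the space of real polynomials in $m$ variables of degree at most $e$, where $e\ge1$. By equivalence of norms and scaling, each child $J$ of the unit cube satisfies
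\begin{equation}\label{scale}
\rho^e\|P\|\ll\|P\|_J\ll\|P\|\qquad(P\in\PP_e).
\end{equation}
We use the Remez inequality of Brudnyi \& Ganzburg \cite{BG} in the form
\begin{equation}\label{remez}
\big|\{z\in[-1,1]^m:|P(z)|\le\theta^e\|P\|\}\big|\ll\theta\qquad(0\ne P\in\PP_e,\ \theta>0).
\end{equation}
It implies that there is $c_*>0$ such that, for every homogeneous $P\in\PP_l$,
\begin{equation}\label{sphere}
|P(v)|\ge c_*\|P\|\quad\text{for a proportion at least $1-\tfrac1{2m}$ of unit vectors $v$.}
\end{equation}

The first lemma is the source of the exponent $\omega$.

\begin{lem}\label{wronsk}
Let $V\subset\PP_l$ be a subspace with basis $P_1,\dots,P_j$, $j\ge1$, such that $\dim V/(V\cap\PP_1)\le L-1$. Then the unit cube has a weighting for which
\[
d_J(P_1,\dots,P_j)\gg\big(\rho^lb(J)^{l-\omega}\big)^j\,d(P_1,\dots,P_j)
\]
for all children $J$. The constants do not depend on $V$.
\end{lem}

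\begin{proof}
We may take the basis orthonormal. Order the multi-indices $\gamma$ by their degree $|\gamma|$ and then lexicographically. The rows $(\partial^\gamma P_1,\dots,\partial^\gamma P_j)$ have rank $j$ over the field of rational functions. Let $S$ be the set of the $j$ indices whose row is not in the span of the preceding rows. Differentiating a linear relation shows that if $\gamma\notin S$, then increasing a coordinate of $\gamma$ gives an index outside $S$. Thus $S$ is closed under decreasing coordinates. We claim that
\[
u:=\sum_{\gamma\in S}|\gamma|\le j\omega.
\]

On a line parallel to the $i$-th axis, the elements of $S$ have $\gamma_i=0,1,\dots,t$ for some $t$, and they satisfy $t-\gamma_i\le l-|\gamma|$. Hence $\sum_S\gamma_i\le\sum_S(l-|\gamma|)=jl-u$. Summing over $i$ gives $u\le jlm/(m+1)$.

Next, the degrees occurring in $S$ form an initial segment of $0,1,2,\dots$. So $u\le j(j-1)/2$, which is at most $jL/2$ if $j\le L+1$. Moreover, at least $\dim(V\cap\PP_1)\ge j-L+1$ elements of $S$ have degree at most one. For $j>L+1$ this gives
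\[
u\le(j-L)+(2+\dots+L)=\frac{jL}2-\frac{(L-2)(j-L-1)}2\le\frac{jL}2.
\]
The claim follows.

We have shown that some generalised Wronskian $D=\det(\partial^\gamma P_i)_{\gamma\in S,\,i\le j}$ of total order $u\le j\omega$ is non-zero. There are finitely many possible $S$, and the orthonormal $j$-tuples satisfying the hypothesis form a compact set. We can therefore choose such a $D$ with $\|D\|\gg1$. Its degree is at most $e:=jl-u\ge1$.

Let $\theta_J$ be the point of $[\rho,1]$ nearest to $(\sup_J|D|/\|D\|)^{1/e}$, and put $b(J)=\theta_J/\rho$. This is a weighting by \eqref{remez}. Also $\sup_J|D|\gg\theta_J^e$, where we use \eqref{scale} if $\theta_J=\rho$. For $z\in J$ the functionals $P\mapsto\rho^{|\gamma|}\partial^\gamma P(z)$ on $\PP_l$ have bounded norm with respect to $\|\cdot\|_J$. Consequently
\[
d_J(P_1,\dots,P_j)\gg\rho^u\sup_J|D|\gg\rho^{jl}b(J)^{jl-u}\ge\big(\rho^lb(J)^{l-\omega}\big)^j.\qedhere
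\]
\end{proof}

\begin{lem}\label{lattice}
Let $B'\subset B$ be convex hulls of finite subsets of $\ZZ^p$, both symmetric about the origin and spanning the same subspace. Let $\ell_1,\ell_2$ be linear forms with $|\ell_i|\le u_i$ on $B'$. If $\bz_1,\bz_2\in B$ and $\Delta=|\det(\ell_i(\bz_j))|>0$, then
\[
\#(B'\cap\ZZ^p)\ll_p\frac{u_1u_2}{\Delta}\,\#(B\cap\ZZ^p).
\]
\end{lem}

\begin{proof}
Work in the common span. If the lattice points of a symmetric convex body span the space, their number is comparable to the volume of the body divided by the covolume of the lattice. This follows from the classical theorems of Blichfeldt and van der Corput; see \cite{GL}. It therefore suffices to compare volumes.

Take $\ell_1,\ell_2$ as the first two coordinates, and let $v$ be the volume of the section $B_0=B\cap\{\ell_1=\ell_2=0\}$, with $v=1$ if the span is a plane. Each parallel section of $B'$ lies in a translate of $2B_0$, so $\vol B'\ll u_1u_2v$. On the other hand $3B\supset B_0+[-1,1]\bz_1+[-1,1]\bz_2$, so $\vol B\gg\Delta v$.
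\end{proof}

For curves, the next lemma is \cite[Proposition 2.13]{BY}.

\begin{lem}\label{order}
The points at which $\bff$ is $l$-non-degenerate for some $l$, but for no $l\le L$, form a set of dimension at most $m-1$.
\end{lem}

\begin{proof}
Let $V_k(x)$ be the span of the derivatives of $\bff$ at $x$ of orders $1,\dots,k$. At a point in question, with $l$ minimal, $\dim V_k(x)$ rises from $m$ to $n$ in $l-1>n-m$ steps, the last of which is non-zero. So for some $k$ the map $\bff$ is $C^{(k+2)}$ near $x$ and $V_k(x)=V_{k+1}(x)\ne V_{k+2}(x)$. Let $Y$ be the set of such $x$ with given values of $k$ and $d=\dim V_k(x)$.

Fix $x_0\in Y$. Choose derivatives $v_1,\dots,v_d$ of $\bff$ of order at most $k$ that form a basis of $V_k(x_0)$ at $x_0$. Choose also a derivative $v$ of order $k+1$ and an index $i$ with $\partial_iv(x_0)\notin V_k(x_0)$. Near $x_0$ the $C^{(1)}$ map $v_1\wedge\dots\wedge v_d\wedge v$ vanishes on $Y$. Its $i$-th derivative at $x_0$ is $v_1\wedge\dots\wedge v_d\wedge\partial_iv\ne0$. Thus $Y$ lies locally in a $C^{(1)}$ hypersurface of $\RR^m$.
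\end{proof}

\subsection{Further observations}\label{obs}
The set of $l$-non-degenerate points is open, and for $l\le L$ we have
\[
l-\sigma(l-\omega)=(1-\sigma)l+\sigma\omega\le L(1-\sigma/2)=\alpha(s).
\]
By Lemma~\ref{order}, Theorem~\ref{local} therefore implies Theorem~\ref{main}.

We now assume the hypotheses of Theorem~\ref{local}. Since $\bff$ is locally bi-Lipschitz, we work in $U$ and write $\la$ for $\la\circ\bff$. It suffices to consider a cube $U_0$ with closure in $U$. After decreasing $\alpha$ if necessary, fix $\beta$ with
\begin{equation}\label{beta}
1\le l-\sigma(l-\omega)<\beta<\alpha<l.
\end{equation}
The series \eqref{sum} equals $\sum q^n(\psi(q)/q)^\sigma$. It still converges when $\psi(q)$ is replaced by $\max\{\psi(q),q^{-(n+2)/\sigma}\}$, and its terms tend to zero. So we may assume that
\begin{equation}\label{psi}
q^{-(n+2)/\sigma}\le\psi(q)\le q^{-1}\qquad\text{for large }q.
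\end{equation}

Implied constants may depend on all the data fixed so far. We choose $\rho$ small in terms of these data, and then $r_0$ small in terms of $\rho$. We divide $U_0$ into cubes of side $r_0$ and fix one of them, $I_0$. The symbol $\ll_*$ allows the constant to depend on $\rho$ and $I_0$ as well.

Throughout we write
\[
F=a_0+\ba\cdot\bff,\qquad G=F+\la.
\]
For $x\in I_0$ and $r\le r_0$, let $\TT_F$ be the Taylor polynomial of degree $l$ of $z\mapsto F(x+rz)$ at $0$. Let $\TT_G$ be the sum of $\TT_F$ and the Taylor polynomial of degree $\lfloor\alpha\rfloor$ of $\la(x+rz)$. By non-degeneracy there is a constant $q_0$ such that
\begin{equation}\label{lower}
\|\TT_F-\TT_F(0)\|\gg|\ba|r^l,\qquad\text{and}\qquad\|\TT_G-\TT_G(0)\|\gg|\ba|r^l\quad\text{if }|\ba|\ge q_0.
\end{equation}
The remainders are $o(|\ba|r^l)$ for $F$ and $O(r^\alpha)$ for $\la$, uniformly as $r\to0$. Hence, for $r_0$ small enough and in the norm of $C^{(1)}([-1,1]^m)$,
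\begin{align}
\|F(x+r\,\cdot)-\TT_F\|_{C^{(1)}}&\le\rho^{2l}\|\TT_F\|,\label{TF}\\
\|G(x+r\,\cdot)-\TT_G\|_{C^{(1)}}&\le\rho^{2l}(\|\TT_G\|+r^\beta)\qquad\text{if }|\ba|\ge q_0.\label{TG}
\end{align}
These estimates hold for all real $(a_0,\ba)$. The second says that $G$ behaves like a polynomial on a cube of side $r$ as long as its size there is at least $r^\beta$.

\section{Proof of Theorem~\ref{local}}

Let $C_0$ be a large constant, independent of $\rho$. Each solution $(a_0,\ba)$ of $|G(x)|<\psi(|\ba|)$ at a point $x\in I_0$ falls under at least one of the following cases.

\begin{description}
\item[Case I] $|\nabla F(x)|\ge C_0$.
\item[Case IIa] $\|G\|_I<r(I)^\beta$ for some cube $I\ni x$ of the tree.
\item[Case IIb] $|\nabla F(x)|<C_0$, and $\|G\|_I\ge r(I)^\beta$ for every cube $I\ni x$ of the tree.
\end{description}

For each case we show that the set of $x$ at which it occurs with arbitrarily large $|\ba|$ is $\HH^s$-null. The smoothness threshold arises in Case~IIa. The lack of monotonicity matters only in Case~IIb.

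\subsection{Establishing Case I}
Fix $\ba$ with $q=|\ba|$ large, and write $\psi=\psi(q)$. By non-degeneracy, at a given point of $I_0$ some homogeneous Taylor term of $F$, of degree $k\in[1,l]$, has norm $\gg q$. Applying \eqref{sphere} to a random rotation of the standard basis, and using uniform continuity, we find an orthonormal basis $v_1,\dots,v_m$ with
\begin{equation}\label{dirs}
|\partial_{v_i}^kF|\gg q\quad\text{on the tripled cube }3I_0\qquad(1\le i\le m).
\end{equation}

For $g=2^jC_0\ll q$, $j\ge0$, let $X_g$ be the set of $x\in I_0$ such that $g\le|\nabla F(x)|<2g$ and $|G(x)|<\psi$ for some $a_0\in\ZZ$. Put $\delta=\psi/g$. By \eqref{psi} we have $q\delta\le1/C_0$. So on the $\delta$-neighbourhood $X_g'$ of $X_g$ we have $g/2\le|\nabla F|\le3g$, and $\ba\cdot\bff+\la$ is within $O(\psi)$ of an integer.

If $k\ge2$, put
\[
Y_{g,i}=\{y\in3I_0:g/(2\sqrt m)\le|\partial_{v_i}F(y)|\le3g\}.
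\]
If $k=1$, only boundedly many $g\asymp q$ occur, and we put $Y_{g,i}=3I_0$. In both cases $X'_g\subset\bigcup_iY_{g,i}$ and $\sum_g|Y_{g,i}|\ll1$.

By \eqref{dirs} and Rolle's theorem, a line in direction $v_i$ meets $Y_{g,i}$ in boundedly many intervals. Since $\nabla\la$ is bounded and $C_0$ is large, $\ba\cdot\bff+\la$ is monotonic on each of them, with derivative $\asymp g$ in modulus. Such an interval of length $\ell$ therefore meets $X_g'$ in measure $\ll(1+g\ell)\psi/g$. By Fubini's theorem,
\[
|X_g'|\ll\psi/g+\psi\sum_i|Y_{g,i}|,\qquad\text{whence}\qquad\sum_g|X'_g|\ll\psi.
\]
The set $X_g$ is covered by $\ll\delta^{-m}|X_g'|$ balls of radius $\delta\gg\psi/q$. Thus
\[
\sum_g\HH^s_\infty(X_g)\ll(\psi/q)^{s-m}\psi=\psi^\sigma q^{1-\sigma}.
\]
There are $\ll q^{n-1}$ vectors $\ba$ with $|\ba|=q$. Case~I now follows from \eqref{HC} and the convergence of \eqref{sum}.

\subsection{Establishing Case IIa}\label{IIa}
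Let $Z$ be the set of $x$ at which Case~IIa occurs with arbitrarily large $|\ba|$. We prove that $\dim Z<s$.

\subsubsection{A height function}
Let $\Lambda$ be the lattice of functions $F$ with $(a_0,\ba)\in\ZZ^{n+1}$. For a sublattice $\Gamma$ let $d_I(\Gamma)$ be its covolume in the norm $\|\cdot\|_I$, with $d_I(\{0\})=1$.

Let $J$ be a child of $I$, and rescale $I$ to the unit cube. By \eqref{scale} and \eqref{TF}, the linear map $F\mapsto\TT_F$ changes both $\|\cdot\|_I$ and $\|\cdot\|_J$ by a factor of at most two. It sends affine functions to $\PP_1$, and these have codimension $L-1$ in the real span of $\Lambda$. Hence every $\Gamma$ of rank $j\ge1$ satisfies
\begin{equation}\label{crude}
\rho^ld_I(\Gamma)^{1/j}\ll d_J(\Gamma)^{1/j}\ll d_I(\Gamma)^{1/j},
\end{equation}
and Lemma~\ref{wronsk} provides a weighting $b_\Gamma$ of $I$ with
\begin{equation}\label{fine}
d_J(\Gamma)^{1/j}\gg\rho^lb_\Gamma(J)^{l-\omega}d_I(\Gamma)^{1/j}.
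\end{equation}

Call $G\in\Lambda+\la$ \emph{tame on $I$} if $|\ba|\ge q_0$ and $\|G\|_I\ge r(I)^\beta$. In that case the error in \eqref{TG} is $\ll\rho^{2l}\|\TT_G\|$. The same reasoning with $j=1$ then gives a weighting $b_G$ of $I$ with
\begin{equation}\label{tame}
\|G\|_J\gg\rho^lb_G(J)^{l-\omega}\|G\|_I\ge\rho^l\|G\|_I.
\end{equation}

For a number $A$ to be chosen shortly, define
\[
\Phi(I):=\min_\Gamma A^{-j}d_I(\Gamma)^{1/j},\qquad j=\operatorname{rank}\Gamma,
\]
where $\Gamma$ runs over the non-zero sublattices of $\Lambda$. The minimum is attained at a primitive sublattice.

\begin{lem}\label{step}
For a suitable $A=A(\rho)$, every cube $I$ has a weighting such that
\[
\min\{\Phi(J),\|G\|_J\}\gg\rho^lb(J)^{l-\omega}\min\{\Phi(I),\|G\|_I\}
\]
for all children $J$ and all $G$ that are tame on $I$.
\end{lem}

\begin{proof}
By \eqref{crude}, a sublattice attaining $\Phi(J)$ for some child $J$ satisfies
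\begin{equation}\label{near}
A^{-j}d_I(\Gamma)^{1/j}\le K_0\Phi(I),\qquad K_0=C\rho^{-l},
\end{equation}
where $C\ge1$ does not depend on $A$. Take $A=2K_0^{n+1}$.

At most one primitive sublattice of each rank satisfies \eqref{near}. Indeed, suppose $\Gamma\ne\Gamma'$ are two of rank $j$. Their intersection and sum have ranks $j-i$ and $j+i$ for some $i\ge1$. The standard covolume inequality (see \cite[Lemma 5.6]{EMM}) is the middle step in
\[
\Phi(I)^{2j}A^{2j^2+2i^2}\le d_I(\Gamma\cap\Gamma')\,d_I(\Gamma+\Gamma')\le d_I(\Gamma)\,d_I(\Gamma')\le(K_0\Phi(I))^{2j}A^{2j^2}.
\]
This forces $A\le K_0^{n+1}$, a contradiction.

Next, every non-zero $F\in\Lambda$ has $\|F\|_I\ge A\Phi(I)$. By subtraction, at most one $G^*\in\Lambda+\la$ has $\|G^*\|_I<A\Phi(I)/2$.

Let $b$ be the minimum of the weightings $b_\Gamma$, for primitive $\Gamma$ satisfying \eqref{near}, and of $b_{G^*}$ if $G^*$ exists and is tame. This involves at most $n+2$ weightings. Now \eqref{fine} gives the required bound for $\Phi(J)$, and \eqref{tame} gives it for $\|G^*\|_J$. Every other tame $G$ has $\|G\|_J\gg\rho^lA\Phi(I)\ge\Phi(I)$. This suffices, since $\rho^lb(J)^{l-\omega}\le1$.
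\end{proof}

\subsubsection{Covering the set $Z$}
Let $x\in Z$ and let $G$ be as in Case~IIa, with $|\ba|$ large. Let $I\ni x$ be the first cube with $\|G\|_I<r(I)^\beta$, and let $t$ be its level. By \eqref{lower} and \eqref{TG}, we have $\|G\|_{I_0}\ge\Phi(I_0)$, and $t\to\infty$ as $|\ba|\to\infty$. As $G$ is tame on all earlier cubes containing $x$, Lemma~\ref{step} gives
\[
r_t^\beta>C^{-t}\rho^{lt}w(I)^{l-\omega}\Phi(I_0).
\]
Thus $w(I)\ll_*C^t\rho^{-\sigma_0t}$, where $\sigma_0:=(l-\beta)/(l-\omega)<\sigma$ by \eqref{beta}. By Lemma~\ref{tree}, the number of such cubes of level $t$ is
\[
\ll_*(C\log(1/\rho))^t\rho^{-(m-1+\sigma_0)t}.
\]
Every point of $Z$ lies in one of them for infinitely many $t$. For small enough $\rho$ it follows that $\dim Z<m-1+\sigma=s$.

\subsection{Preliminaries for Case IIb}\label{IIb}
Let $Q$ be a large power of two. Let $E(Q)$ be the set of $x\in I_0$ admitting a solution in Case~IIb with $Q\le|\ba|<2Q$. For each such $x$ fix one solution $G_x$, with vector $\ba_x$. We shall prove that
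\begin{equation}\label{goal}
\HH^s_\infty(E(Q))\ll_*Q^{-\eta}(\log Q)^{l+1},\qquad\eta:=\frac1{32l^2}.
\end{equation}
In view of \eqref{HC}, this will finish the proof.

\subsubsection{Sorting by Taylor coefficients}
Write the polynomial $\TT_{G_x}$ at the point $x$ as
\[
G_x(x)+\sum_{k=1}^lr^kP_{x,k}(z),
\]
where $P_{x,k}$ is homogeneous of degree $k$. Sort the points $x$ according to the powers of two $\Psi,c_1,\dots,c_l$ determined by
\[
\Psi/2<\psi(|\ba_x|)\le\Psi,\qquad c_k/2<\max\{\|P_{x,k}\|,\Psi\}\le c_k.
\]
By \eqref{psi} there are $\ll(\log Q)^{l+1}$ classes. Fix a non-empty class $E$ and put
\[
R(r):=\max_{1\le k\le l}c_kr^k.
\]
By \eqref{lower} we have $Qr^l\ll R(r)\ll Qr$ for $r\le r_0$. The bound on the gradient in Case~IIb gives $c_1\ll1$.

Let $T\ge1$ be the first level with $R(r_T)\le\Psi$, and put $\delta:=r_T$. By \eqref{psi}, $T\le1+C\log Q/\log(1/\rho)$. So for any given constant $C$, a small enough $\rho$ ensures that
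\begin{equation}\label{loss}
T\,(C\log(1/\rho))^T\ll_*Q^\eta.
\end{equation}

For $t<T$ let $k_t$ be the least index at which the maximum $R(r_t)$ is attained. The sequence $k_t$ is non-increasing. Call a level $t<T$ \emph{regular} if $\Psi$ and all the terms $c_jr_t^j$ with $j\ne k_t$ are at most $\rho^{2l}R(r_t)$. The ratio of any two of $\Psi,c_1r_t,\dots,c_lr_t^l$ lies in $[\rho^{2l},\rho^{-2l}]$ for at most $4l+1$ values of $t$. Hence only boundedly many levels are irregular.

Let $I$ be a cube of regular level $t$, let $k=k_t$ and let $x\in E\cap I$. Since $\|G_x\|_I\ge r_t^\beta$, estimate \eqref{TG} shows that $r_t^\beta\ll R(r_t)$. Use coordinates in which $I$ is the unit cube, and put $P_x=P_{x,k}/c_k$. Then $\frac12<\|P_x\|\le1$, because $c_k>2\Psi$, and \eqref{TG} gives
\begin{equation}\label{model}
g_x(y):=\frac{G_x(y)}{R(r_t)}=P_x(y-x)+O(\rho^{2l})\qquad\text{in }C^{(1)}(I).
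\end{equation}

\subsubsection{Two covering lemmas}
The first estimate is effective when $\delta$ is small, and the second when $\delta$ is large.

\begin{lem}\label{one}
If $\ba_x$ is the same for all $x\in E'\subset E$, then $\HH^s_\infty(E')\ll_*Q^\eta\delta^\sigma$.
\end{lem}

\begin{proof}
Let $I$ be a cube of regular level $t$, use the coordinates of \eqref{model}, and fix $x'\in E'\cap I$. For $x\in E'\cap I$ the function $G_x-G_{x'}$ is an integer constant.

If $k\ge2$, then $\nabla g_{x'}(x)=\nabla g_x(x)=O(\rho^{2l})$. So $|\nabla P_{x'}(y-x')|\ll\rho^{k-1}$ for all $y$ in the child containing $x$; indeed $\nabla g_{x'}(y)=\nabla g_x(y)=O(\rho^{k-1})$ there.

If $k=1$, the constant is $\ll R(r_t)=c_1r_t\ll r_0$, so it vanishes. Then $|P_{x'}(y-x')|\ll\rho$ on the child containing $x$.

In either case \eqref{remez} shows that $\ll\rho^{1-m}$ children of $I$ meet $E'$. Therefore $E'$ meets $\ll_*(C\rho^{1-m})^T$ cubes of level $T$, and \eqref{loss} completes the proof.
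\end{proof}

\begin{lem}\label{many}
Let $E'\subset E$ and let $h_1,\dots,h_p$ be $C^{(1)}$ functions, with $p\le n+2$. Suppose that $G_x=\bz_x\cdot(h_1,\dots,h_p)$ for all $x\in E'$, where the vectors $\bz_x\in\ZZ^p$ lie in a box centred at the origin that contains $N$ integer points. Then
\[
\HH^s_\infty(E')\ll_*Q^\eta\bigg(N\Big(\frac{\Psi^2}{\delta Q^2}\Big)^{\sigma}\bigg)^{1/(2l)}.
\]
\end{lem}

\begin{proof}
For a cube $I$ meeting $E'$, let $B(I)$ be the convex hull of $\{\pm\bz_x:x\in E'\cap I\}$, and let $N(I)=\#(B(I)\cap\ZZ^p)$. The sets $B(I)$ decrease along each branch of the tree, and $1\le N(I)\le N$.

\smallskip
\emph{Step 1: the weighting.} Let $I$ be of regular level $t$, with $k=k_t$, and use the coordinates of \eqref{model}. For $x,x'\in E'\cap I$ and a unit vector $v$, put
\[
D_{x,x',v}(y):=P_x(y-x)\,\partial_vP_{x'}(y-x')-P_{x'}(y-x')\,\partial_vP_x(y-x).
\]
In each child $J$ meeting $E'$ choose $y_J\in E'\cap J$. Let $\theta_J$ be the point of $[\rho,1]$ nearest to
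\[
\sup_{x,x',v}|D_{x,x',v}(y_J)|^{1/(2k-1)},
\]
and put $b(J)=\theta_J/\rho$. For all other children, and at all other levels, put $b(J)=1/\rho$.

To verify \eqref{weight}, it suffices to show that for $\rho\le\theta<1$ every $\theta$-separated subset $Y$ of $\{y_J:\theta_J\le\theta\}$ has $\ll\theta^{1-m}$ elements. By \eqref{sphere} and averaging, there is a unit vector $v$ such that $|P_y(v)|\ge c_*/2$ for at least half of the points $y\in Y$. Discard the others. Cover $I$ by $\ll\theta^{1-m}$ tubes in direction $v$ with cross-sections of diameter at most $\theta$.

Let $M$ be a large constant. A piece of tube of length $M\theta$ contains $O(M)$ points of $Y$. Suppose that a tube contains more than $CM$ points, and let $x,y,x'$ be the first, the median and the last of them in direction $v$. Then
\[
y-x=\xi(v+O(1/M)),\qquad y-x'=\xi'(v+O(1/M)),
\]
where $\xi\ge M\theta$ and $\xi'\le-M\theta$. By homogeneity and Euler's identity,
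\[
D_{x,x',v}(y)=(\xi\xi')^{k-1}(\xi-\xi')\big(kP_x(v)P_{x'}(v)+O(1/M)\big).
\]
For large $M$ this exceeds $\theta^{2k-1}$ in modulus, contrary to $y\in Y$. So each tube contains boundedly many points, and \eqref{weight} holds.

\smallskip
\emph{Step 2: the decay of $N(I)$.} We claim that if $t$ is regular and $B(J)$ has the same span as $B(I)$, then
\begin{equation}\label{decay}
N(J)\ll b(J)^{-(2k-1)}N(I).
\end{equation}
This is trivial if $\theta_J=\rho$. Otherwise choose $x,x',v$ with $|D_{x,x',v}(y_J)|\ge\frac12\theta_J^{2k-1}$. Let $\ell_1(\bz)$ and $\ell_2(\bz)$ be the value and the derivative in direction $v$, at $y_J$, of the function $\bz\cdot(h_1,\dots,h_p)/R(r_t)$. By \eqref{model}, we have $|\ell_1|\ll\rho^k$ and $|\ell_2|\ll\rho^{k-1}$ on $B(J)$. The determinant of these forms at $\bz_x,\bz_{x'}\in B(I)$ is $D_{x,x',v}(y_J)+O(\rho^{2l})$, which is $\gg\theta_J^{2k-1}$ in modulus. Lemma~\ref{lattice} now gives \eqref{decay}.

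Fix $x\in E'$ and let $I_t$ be the cube of level $t$ containing it. Put $e_t=2k_t-1$ for $t<T$ and $e_T=0$. Along this branch the dimension of the span drops at most $p$ times, and boundedly many levels are irregular. At those steps we use only $N(J)\le N(I)$ and $b(J)\le1/\rho$. Multiplying over all steps, we obtain
\begin{equation}\label{product}
\prod_{t=1}^Tw(I_t)^{e_{t-1}-e_t}=\prod_{t=0}^{T-1}b(I_{t+1})^{e_t}\ll_*C^TN.
\end{equation}

\smallskip
\emph{Step 3: the cover.} Since $R(r_{t+1})\ge\rho^{k_t}R(r_t)$, we have
\[
\rho^{e_0+\dots+e_{T-1}}\le\frac{R(r_T)^2/r_T}{R(r_0)^2/r_0}\ll_*\frac{\Psi^2}{\delta Q^2}.
\]
Let $0<\kappa\le1$, and suppose that $w(I_t)>\kappa\rho^{-\sigma t}$ for all $1\le t\le T$. The exponents $e_{t-1}-e_t$ are non-negative and their sum is $e_0<2l$. So the left side of \eqref{product} is at least $\kappa^{2l}\rho^{-\sigma(e_0+\dots+e_{T-1})}$. This is impossible if we define $\kappa$ by
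\[
\kappa^{2l}=C_1C^TN\Big(\frac{\Psi^2}{\delta Q^2}\Big)^\sigma,
\]
with $C_1$ large enough in terms of $\rho$ and $I_0$.

If this $\kappa$ is at most one, then $E'$ is covered by the cubes $I$ of levels $1\le t\le T$ with $w(I)\le\kappa\rho^{-\sigma t}$. Lemma~\ref{tree} gives
\[
\HH^s_\infty(E')\ll\kappa\,T(C\log(1/\rho))^T.
\]
If $\kappa>1$, the same bound follows by covering $E'$ with $I_0$. It remains to apply \eqref{loss}.
\end{proof}

\subsection{Establishing Case IIb}
Let $K\ge1$ be the number of $q\in[Q,2Q)$ with $\Psi/2<\psi(q)\le\Psi$. The convergence of \eqref{sum} gives
\begin{equation}\label{K}
KQ^n(\Psi/Q)^\sigma\ll1.
\end{equation}
Put $X:=KQ^{n-1}\delta^\sigma$. Then \eqref{K} implies
\[
Q^{n+1}\Big(\frac{\Psi^2}{\delta Q^2}\Big)^\sigma\ll\frac1{KX}.
\]
We estimate the content of $E$ in three ways.

First, $\ba_x$ takes $\ll KQ^{n-1}$ values. Lemma~\ref{one} gives
\begin{equation}\label{b1}
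\HH^s_\infty(E)\ll_*Q^\eta X.
\end{equation}

Secondly, apply Lemma~\ref{many} to all of $E$, with the functions $1,f_1,\dots,f_n,\la$. Since $|a_0|\ll Q$ and the coefficient of $\la$ is $1$, we may take $N\ll Q^{n+1}$. Hence
\begin{equation}\label{b2}
\HH^s_\infty(E)\ll_*Q^\eta(KX)^{-1/(2l)}.
\end{equation}

Thirdly, split $E$ into at most $2nK$ parts according to the position $i$ and the value $a_i$ of a coordinate of $\ba_x$ of largest modulus. On each part apply Lemma~\ref{many} with the functions $1$, $f_j$ $(j\ne i)$ and $a_if_i+\la$. Now $N\ll Q^n$, so
\begin{equation}\label{b3}
\HH^s_\infty(E)\ll_*Q^\eta K(QKX)^{-1/(2l)}.
\end{equation}

Let $\zeta=1/(8l)$. If $X\le Q^{-\zeta}$ we use \eqref{b1}. If $X>Q^{-\zeta}$ and $K\ge Q^{2\zeta}$ we use \eqref{b2}. In the remaining case we use \eqref{b3}. The factor multiplying $Q^\eta$ is then at most
\[
Q^{-\zeta},\qquad Q^{-\zeta/(2l)},\qquad Q^{2\zeta-(1-\zeta)/(2l)}
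\]
respectively. Each of these is at most $Q^{-1/(16l^2)}=Q^{-2\eta}$. Summing over the classes $E$ proves \eqref{goal}, and with it Theorems~\ref{local} and~\ref{main}.\qed

\section{Proof of Theorem~\ref{sharp}}\label{counter}

Now $0<\sigma<1$ and $\alpha:=\alpha(s)=L(1-\sigma/2)$. We build $\la$ from the integer polynomials $(qx-p)^L$, each cut off near its root. The first task is to choose the fractions $p/q$.

\subsection{A Cantor set}

\begin{lem}\label{farey}
Let $I$ be a compact interval and $0<\ep<1$. There are finitely many intervals $B=[p/q-r,p/q+r]$ with $q^2r^\sigma\le\ep$, whose doubles are disjoint and lie in $I$, and a probability measure $\nu$ on their union, uniform on each $B$, such that
\[
\nu(B)\le\ep|B|^\sigma\qquad\text{and}\qquad\nu(Y)\ll|Y|/|I|+\ep|Y|^\sigma
\]
for all intervals $Y$. The implied constant depends only on $\sigma$.
\end{lem}

\begin{proof}
Fix an integer $M$, large in terms of $\ep$ and $|I|$. We choose $M$ generations of intervals, using a rapidly increasing sequence $Q_1,\dots,Q_M$ and the radii $r_i=(\ep Q_i^{-2})^{1/\sigma}$.

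Let $O_i$ be the middle half of $I$ with the triples of all earlier intervals removed. The centres of generation $i$ are the fractions in $O_i$ with denominator at most $Q_i$. They are $Q_i^{-2}$-separated, and $r_iQ_i^2\to0$ as $Q_i\to\infty$ because $\sigma<1$. So if the $Q_i$ are large and increase fast enough, all the doubles are disjoint and lie in $I$, we have $r_{i+1}\le r_i/2$, and $|O_i|\ge|I|/4$ for each $i$. Since $O_i$ is a finite union of intervals, the equidistribution of Farey fractions lets us also ensure that generation $i$ has $n_i\gg|I|Q_i^2$ members.

Give each of them mass $1/(Mn_i)\ll r_i^\sigma/(M\ep|I|)$. By the choice of $M$ this is at most $\ep|B|^\sigma$. An interval $Y$ meets at most $3+|Y|Q_i^2$ members of generation $i$. Their contribution to $\nu(Y)$ is therefore
\[
\ll\frac{|Y|}{M|I|}+\ep\min\{r_i^\sigma,|Y|r_i^{\sigma-1}\}.
\]
Summing over $i$ proves the lemma, as the $r_i$ decrease geometrically.
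\end{proof}

Let $\BB_0=\{[0,1]\}$ and let $\mu_0$ be Lebesgue measure on $[0,1]$. For $j\ge1$, apply Lemma~\ref{farey} to every $I\in\BB_{j-1}$, with a number $\ep_j\le2^{-j}$ to be specified below. Let $\BB_j$ be the resulting family of intervals, let $\nu_I$ be the resulting measures, and put $\mu_j=\sum_I\mu_{j-1}(I)\nu_I$. Then $\mu_j(B)\le\ep_j|B|^\sigma$ for $B\in\BB_j$.

At most two members of $\BB_j$ meet an interval $Y$ without being contained in it. So for $j\ge1$,
\[
\mu_{j+1}(Y)\le\mu_j(Y)+C(\ep_j+\ep_{j+1})|Y|^\sigma.
\]
A weak limit $\mu$ of the $\mu_j$ is a probability measure on $\mathcal K=\bigcap_j\bigcup_{B\in\BB_j}B$. It satisfies $\mu(Y)\le\mu_j(Y)+C2^{-j}|Y|^\sigma$ for all open intervals $Y$ and all $j\ge1$. Each $\mu_j$ has bounded density, so $\mu(Y)=o(|Y|^\sigma)$ uniformly as $|Y|\to0$. The mass distribution principle, applied to the product of $\mu$ with Lebesgue measure, gives
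\begin{equation}\label{infinite}
\HH^s(\mathcal K\times[0,1]^{m-1})=\infty.
\end{equation}

\subsection{The inhomogeneous function}
Fix a smooth function $\chi$ supported in $(-2,2)$ and equal to $1$ on $[-1,1]$. For $B\in\BB_j$, $j\ge1$, with centre $p/q$ and radius $r$, put
\[
u_B(x):=(qx-p)^L\chi\Big(\frac{x-p/q}{r}\Big),\qquad u_j:=\sum_{B\in\BB_j}u_B.
\]
For $0\le i\le L$ we have
\[
|u_B^{(i)}|\ll q^Lr^{L-i}=(q^2r^\sigma)^{L/2}r^{\alpha-i}\le\ep_jr^{\alpha-i}.
\]
Since $\alpha<L$, it follows that $\|u_B\|_{C^{(\alpha)}}\ll\ep_j$. The supports are disjoint, so $\|u_j\|_{C^{(\alpha)}}\ll\ep_j$ too. Hence $u=\sum_{j\ge1}u_j$ belongs to $C^{(\alpha)}(\RR)$.

On each $B\in\BB_j$ the function $u_1+\dots+u_j$ coincides with an integer polynomial $P_B$ of degree $L$ whose leading coefficient is at least $j$. Let $H_B\ge j$ be the largest modulus of its non-constant coefficients. We choose each $\ep_i$ so small that $\sup|u_i|<2^{-i}\psi(H_B)$ for all of the finitely many $B\in\BB_1\cup\dots\cup\BB_{i-1}$. Then
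\[
|P_B(x)-u(x)|\le\sum_{i>j}|u_i(x)|<\psi(H_B)\qquad(x\in B\in\BB_j).
\]

Finally, put $\la(\mathbf y)=-u(y_1)$. The functions $x_1,\dots,x_1^L$ are coordinates on $\MM_{m,n}$. So every point of $\MM_{m,n}$ with $x_1\in\mathcal K$ belongs to $W(\la,\psi)$, and the theorem follows from \eqref{infinite}.\qed

\end{document}
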